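\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
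\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}

\title{Stability and endoscopic transfer of nilpotent orbital integrals on reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\bigskip

Let $F$ be a $p$-adic field and $G$ a connected reductive group over $F$. We prove Assem's conjectures on the support of stable nilpotent distributions and of their endoscopic transfers, with no restriction on $G$ or on $p$. Stable nilpotent distributions decompose along the special geometric orbits, and transfer acts on orbits by truncated induction of Springer representations. We also treat non-standard endoscopy. The method is global, and rests on a non-vanishing theorem for the nilpotent term of the trace formula.

\section{Introduction}

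Let $F$ be a finite extension of $\Q_p$ and $G$ a connected reductive group over $F$. Lie algebras are denoted by gothic letters and the adjoint action by $gX$. The word \emph{orbit}, used alone, means a nilpotent orbit over the algebraic closure.

Let $\D(\g)$ be the space of invariant distributions on $\g(F)$ with nilpotent support. The integrals over the nilpotent $G(F)$-conjugacy classes form a basis of it. For an orbit $O$, let $\D_O(\g)$ be the span of the integrals over the classes contained in $O$. An exponent $\st$ denotes the subspace of stable distributions.

Cohen \cite{Co} obtained the spectral expansion of a twisted orbital integral on $\GL_{2n}$ by identifying it with the transfer of the Dirac measure of $\SO_{2n+1}$. This identification is a statement about nilpotent distributions, and he proves it by homogeneity. Homogeneity only detects the dimension of an orbit, so it does not settle the same question for other orbits. Assem \cite{As} conjectured that
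\[
\D^{\st}(\g)=\bigoplus_{O\ \text{special}}\D^{\st}_O(\g),
\qquad\qquad
\Tr\big(\D^{\st}_{O'}(\h)\big)\subset \D_{j(O')}(\g).
\]
Here $H$ is an endoscopic group of $G$, $\Tr$ is the transfer, and $j$ is defined by truncated induction of Springer representations.

For large $p$, Waldspurger \cite{W2} proved these conjectures for unramified classical groups, and DeBacker and Kazhdan \cite{DK} treated $G_2$. Tsai \cite{Ts} obtained partial results for ramified unitary groups. Waldspurger \cite{W4} later proved the first formula for all quasi-split groups when $p$ is very large. These works rely on reduction to finite reductive groups, which requires $p$ to be large. As far as we know, the second formula was open in types $F_4$, $E_6$, $E_7$, $E_8$ for every $p$. A twisted version of it for classical groups is taken as a hypothesis in \cite{AC}.

We prove both formulas for all $G$ and all $F$ in Theorems \ref{thm:stab} and \ref{thm:transfer}, and the non-standard analogue in Theorem \ref{thm:ns}. Theorem \ref{thm:stab} also gives generators of $\D^{\st}(\g)$: they are induced from integrals of Brauer characters over covers of orbits. We do not prove Assem's finer description of $\D^{\st}_O(\g)$ by Lusztig's quotient. He stated it for classical groups, and it fails for some orbits of $E_7$ and $E_8$ \cite{W4}.

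We proceed as follows. We realize $F$ as a completion of a number field and consider the nilpotent term $J$ of the trace formula for $\g$. Its local components are nilpotent distributions, and one geometric orbit occurs at all places simultaneously. Information can therefore be carried to $F$ from a complex place, where transfer is given by Springer theory. In the same way we obtain specialness from one place of large residual characteristic, where we quote \cite{W4}.

The difficulty is that the coefficients of $J$ are unknown, so a given local distribution might not occur in it. Theorem \ref{thm:nv} shows that enough of them do. We isolate one class of rational nilpotent elements by a sieve, and then replace Arthur's truncation by one which unfolds. This leaves an Euler product, whose leading term is non-zero because Hecke $L$-functions do not vanish at $1$.

The use of a stable cuspidal function at an auxiliary place follows Kottwitz \cite{Ko2} and Waldspurger \cite{W1}. The idea of truncating by inducing parabolic subgroups is Hoffmann's \cite{Ho}; see also \cite{Ch}. The sieve is a variant of the sieve for thin sets \cite{Se}, and the Euler factors are estimated as for height zeta functions \cite{CLT,Lo}.

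\section{Nilpotent orbital integrals}

\subsection{Stability and Fourier transform}

A function $f\in C_c^\infty(\g(F))$ is \emph{unstable} if its regular semisimple stable orbital integrals vanish. A distribution is \emph{stable} if it kills the unstable functions. To \emph{cut off} $f$ is to multiply it by the characteristic function of the inverse image of a small compact open neighbourhood of $0$ in $(\g/\!/G)(F)$. This does not change $f$ on the nilpotent cone. The spaces $\D(\g)$ and $\D^{\st}(\g)$ are the duals of the finite-dimensional spaces of germs at $0$ of orbital integrals and of stable orbital integrals \cite{HC}.

Fix an additive character and a non-degenerate invariant form on $\g$. For $D\in\D(\g)$, the Fourier transform $\hat D$ is a locally integrable function, locally constant on the regular semisimple set. The Fourier transform preserves the space of functions with vanishing orbital integrals \cite{HC} and the space of unstable functions \cite{W1,Ng}.

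\subsection{Induction and cuspidal functions}

Let $P=MN$ be a parabolic subgroup. The constant term $f\mapsto f_P$ commutes with the Fourier transform. Its transpose $\Ind$ preserves stability and sends $\D_{O_M}(\m)$ into $\D_O(\g)$, where $O$ is the orbit induced from $O_M$ in the sense of \cite{LS}.

Let $\cC(\g)$ be the space of $f\in C_c^\infty(\g(F))$ such that $\hat f$ is supported in the regular elliptic set. Such an $\hat f$ vanishes on proper parabolic subalgebras, so
\begin{equation}\label{eq:cusp}
\int_{\n(F)}f(Y+U)\,dU=0\qquad(P\neq G,\ Y\in\g(F)).
\end{equation}
Let $\cC^{\st}(\g)\subset\cC(\g)$ be the subspace where the orbital integrals of $\hat f$ are constant on stable classes.

\begin{lemma}\label{lem:ind}
If $D\in\D^{\st}(\g)$ vanishes on $\cC^{\st}(\g)$, it is a sum of distributions $\Ind D'$ with $D'\in\D^{\st}(\m)$ and $M\ne G$.
\end{lemma}
\begin{proof}
The function $\hat D$ is stably invariant, so it vanishes on the regular elliptic set. Let $f$ be killed by all the $\Ind D'$. After cutting off $f$, every $f_P$ with $P\neq G$ is unstable. The same then holds for $(\hat f)_P$, so the non-elliptic stable orbital integrals of $\hat f$ vanish. Weyl's integration formula gives $D(f)=0$. We conclude by duality in finite dimension.
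\end{proof}

\subsection{The distributions $\mu_\xi^b$}\label{sub:mu}

Suppose that $G$ is semisimple and simply connected. Let $\xi\in\g(F)$ be nilpotent, with orbit $O$ and centralizer $G_\xi$. Put
\[
R=G_\xi^0,\qquad A=G_\xi/R,\qquad \tO=G/R .
\]
The map $\pi:\tO\to O$ is an $A$-torsor, and $\tO$ carries an invariant volume form $\omega$. An element $b$ of the finite group $\Pic R$ defines, through the $R$-torsor $G\to\tO$, a Brauer class on $\tO$ which vanishes at the base point. For $y\in\tO(F)$ put $\varepsilon_b(y)=\exp(2\pi i\operatorname{inv}b(y))$.

Since $H^1(F,G)=1$, we have $G(F)\backslash\tO(F)=H^1(F,R)$. The functions $\varepsilon_b$ identify this set with the dual of $\Pic R$ (\cite{Ko1}, \cite[\S\S2--3]{CTX}). They therefore form a basis of the invariant functions on $\tO(F)$. Set
\[
\mu_\xi^b(f)=\int_{\tO(F)}f(\pi y)\,\varepsilon_b(y)\,|\omega|.
\]
This converges by \cite{Ra}. The distribution $\mu_\xi^b$ lies in $\D_O(\g)$ and may be zero. As $\xi$ and $b$ vary, the $\mu_\xi^b$ span $\D(\g)$.

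\section{Assem's problem}

\subsection{Endoscopy for Lie algebras}\label{sub:endo}

Let $H$ be an endoscopic datum for $G$. We equip $\h$ with the invariant form deduced from that of $\g$, and use the following facts.

\begin{enumerate}
\item[(T1)] Every $f$ has a transfer $f^H$, and $\widehat{f^H}$ is a fixed non-zero multiple of a transfer of $\hat f$. Over a number field, the unit functions match at almost all places \cite{W1,Ng}. We write $\Tr:\D^{\st}(\h)\to\D(\g)$ for the transposed map.

\item[(T2)] Let $M_H$ be a Levi subgroup of $H$, and suppose that $M_H\ne H$ or that $H$ is not elliptic. Then $\Tr\circ\Ind_{M_H}^H$ is either zero or of the form $\Ind_M^G\circ\Tr$, where $M$ is a proper Levi subgroup of $G$ having $M_H$ as an endoscopic datum.

\item[(T3)] The finite group of outer automorphisms of an elliptic datum $H$ acts on the transfer factor by a character. The corresponding projector $\mathrm{pr}_H$ of $\D^{\st}(\h)$ satisfies $\Tr\circ\mathrm{pr}_H=\Tr$. If a sum $\sum_H\Tr D_H$ over the classes of elliptic data vanishes on $\cC(\g)$, then each $\mathrm{pr}_HD_H$ vanishes on $\cC^{\st}(\h)$.
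\end{enumerate}

After a Fourier transform, (T3) is the orthogonality of transfer factors on the regular elliptic set. For (T2) and (T3), see \cite[\S\S2--3]{Ar3} and \cite[Chapter I]{MW}.

A \emph{non-standard pair} consists of quasi-split simply connected groups $G_1$, $G_2$ and a Galois-equivariant isomorphism $X_*(T_1)\otimes\Q\simeq X_*(T_2)\otimes\Q$ which matches the coroots up to positive multiples \cite[1.7]{W3}. It identifies the Weyl groups and the regular semisimple stable classes, and transfer means equality of stable orbital integrals. Properties (T1) and (T2) hold in both directions. For (T1) see \cite[1.8]{W3}, where the method of \cite{W1} is applied to the non-standard fundamental lemma, proved in \cite{Ng}.

\subsection{The problem}

Let $\ft$ be the abstract Cartan subalgebra and $W$ the Weyl group. Let $\sigma_O$ be the Springer representation attached to $O$ and the trivial local system, normalized to be trivial for the regular orbit. In the lowest degree in which it occurs in the symmetric algebra $S(\ft)$, it occurs once. We identify it with this subspace. The orbit $O$ is \emph{special} if $\sigma_O$ is a special representation.

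Let $O'$ be a special orbit of $\h$. By \cite[1.3 and Theorem 1.5]{Lu}, the $W$-module generated by $\sigma_{O'}\subset S(\ft)$ is $\sigma_O$ for a unique orbit $O=j(O')$ of $\g$. For a Levi subgroup, $j$ is the induction of \cite{LS}, and it preserves specialness. The construction is transitive. It is invariant under the automorphisms of the datum $H$, since these act on $\ft$ through $W$.

\begin{conj}[Assem]
The space $\D^{\st}(\g)$ is the direct sum of the $\D^{\st}_O(\g)$ with $O$ special. For every special orbit $O'$ of $\h$, transfer sends $\D^{\st}_{O'}(\h)$ into $\D_{j(O')}(\g)$.
\end{conj}

Both assertions reduce to the case where $G$ is semisimple and simply connected. Indeed, write $\g=\mathfrak z\oplus\g_{\mathrm{sc}}$. Then $\D^{\st}(\g)=\D^{\st}(\g_{\mathrm{sc}})$, and $H$ determines a datum for $G_{\mathrm{sc}}$ with Lie algebra $\h/\mathfrak z$ and the same transfer factor.

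The only known case that we use is the following.

\begin{thm}[Waldspurger {\cite[1.1]{W4}}]\label{thm:W}
There are constants $c_1,c_2$, depending only on the root system, such that if $G$ is split and $p\ge c_1v_F(p)+c_2$, then $\D^{\st}_O(\g)=0$ for every non-special orbit $O$.
\end{thm}

\subsection{The complex case}

Over $\C$, each orbit carries a single orbital integral $\mu_O$. The normalized regular orbital integrals of $f$ are given by its constant term $f_B$ along a Borel subgroup. The map $f\mapsto f_B$ commutes with the Fourier transform, and sends $C_c^\infty(\g(\C))$ onto $C_c^\infty(\ft(\C))^W$ \cite{Bo}. Transfer means equality of these constant terms, so (T1) holds.

By \cite[\S8]{HK} or \cite[\S10]{Ro}, if $(p_i)$ is a real orthonormal basis of $\sigma_O$, then
\begin{equation}\label{eq:HK}
\mu_O(f)=c_O\sum_i\partial(p_i)\,\bar\partial(p_i)f_B(0),\qquad c_O\neq0 .
\end{equation}

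\begin{lemma}\label{lem:complex}
For a special orbit $O'$ of $\h$, there is $c\ne0$ such that $\mu_{O'}(f^H)=c\,\mu_{j(O')}(f)$ for all $f$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:HK} to $O'$. Since $f_B$ is $W$-invariant, we may replace $\sum p_i\otimes\bar p_i$ by its average over $W$. This average is non-zero by positivity, and it lies on the line $(\sigma_{j(O')}\otimes\bar\sigma_{j(O')})^W$.
\end{proof}

\section{The nilpotent term of the trace formula}

In this section $k$ is a totally imaginary number field and $G$ is a connected reductive $k$-group with anisotropic centre. We write $[G]=G(k)\backslash G(\A)$ and fix a finite place $v_1$. A \emph{test function} is a product $f=\bigotimes f_v\in C_c^\infty(\g(\A))$ with $f_{v_1}\in\cC(\g)$.

We denote by $S$ the set of all places above $\infty$ and above a large finite set of primes, with $f_v=\mathbf 1_{\g(\fo_v)}$ for $v\notin S$. Implied constants may depend on $G$, $S$ and $f$. The letter $c$ denotes various positive constants.

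\subsection{Reduction theory}

Fix a minimal parabolic $k$-subgroup and a maximal split torus in it. Let $\fa^+$ be the closed positive chamber in the real cocharacter space. For $a\in\fa^+$, let $e^a\in G(k\otimes\R)$ be the corresponding element and $\delta(a)$ its modulus. There is a compact set $\Omega\subset G(\A)$, which we may assume integral outside $S$, such that $G(\A)=G(k)e^{\fa^+}\Omega$ and
\begin{equation}\label{eq:siegel}
\int_{[G]}|\phi|\ll\int_{\fa^+}\sup_{e^a\Omega}|\phi|\;\delta(a)^{-1}da .
\end{equation}

Choose a basis of $\g(k)$ made of weight vectors, and a large integer $c_0$ invertible outside $S$. Let $\Lambda_a$ be the set of $X\in\g(k)$ whose coordinates lie in $c_0^{-1}\fo_k$, those of weight $\beta$ having all their complex absolute values at most $c_0e^{\beta(a)}$. If $g\in e^a\Omega$ and $f(g^{-1}X)\ne0$, then $X\in\Lambda_a$. Clearly $|\Lambda_a|\ll\delta(a)$.

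Let $P=MN$ be standard. Suppose that $\alpha(a)\ge t_0$ for the simple roots $\alpha$ outside $M$, with $t_0$ large. Then $\Lambda_a=(\Lambda_a\cap\m)\times(\Lambda_a\cap\n)$, and the second factor is the set of lattice points in a box with sides $\gg e^{t_0}$. Hence:
\begin{enumerate}
\item[(C1)] A non-zero polynomial of bounded degree vanishes on a proportion $O(e^{-t_0})$ of $\Lambda_a\cap\n$.
\item[(C2)] Congruence conditions of density $\rho$, modulo an integer $Q\le e^{t_0}$ prime to $S$, hold on a proportion $O(\rho)$ of $\Lambda_a\cap\n$.
\end{enumerate}

For a maximal parabolic $k$-subgroup $P$, let $\mathbf e_P$ be a $k$-basis of the line $\bigwedge^{\mathrm{top}}\n_P\subset\bigwedge\g$. Fix an adelic norm on $\bigwedge\g$ and put
\[
h_P(g)=-c_P\log\|g^{-1}\mathbf e_P\| .
\]
The constant $c_P>0$ depends only on the type of $P$ and is chosen as follows. For the standard subgroup $P_\alpha$ and $g\in e^a\Omega$, we have $h_{P_\alpha}(g)=\varpi_\alpha(a)+O(1)$, where $\varpi_\alpha$ is a multiple of the fundamental weight. We require $\varpi_\alpha(a_0)=1$, where $a_0$ is the point at which all simple roots equal $1$.

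Put also $\mathbf e_G=1$, $c_G=1$ and $h_G=0$. The function $h=\max_Ph_P$ is defined on $[G]$.

\begin{lemma}\label{lem:height}
For $g\in e^a\Omega$ we have $1+h(g)\asymp1+\|a\|$. If $h(g)$ is large, the maximum is attained at a standard $P_\alpha$ with $\alpha(a)\ge h(g)-O(1)$.
\end{lemma}
\begin{proof}
Let $P\ne P_\alpha$ be conjugate to $P_\alpha$. By the Bruhat decomposition, $\mathbf e_P$ has a non-zero component whose weight is a Weyl conjugate of the weight of $\mathbf e_{P_\alpha}$, distinct from it. The product formula gives
\[
h_P(g)\le\varpi_\alpha(a)-c\,\alpha(a)+O(1).
\]
So $h(g)=\lambda+O(1)$ with $\lambda=\max_\alpha\varpi_\alpha(a)$, which proves the first assertion.

If the maximum is attained at a subgroup of type $\alpha$, then $\varpi_\alpha(a)=\lambda+O(1)$. Thus $\lambda a_0-a$ is a non-negative combination of simple coroots in which $\alpha^\vee$ has a bounded coefficient. Applying $\alpha$ gives $\alpha(a)\ge\lambda-O(1)$. For large $\lambda$, the displayed inequality then excludes $P\neq P_\alpha$.
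\end{proof}

\subsection{The distribution $J$}

Put $\theta_f(g)=\sum_Xf(g^{-1}X)$, where $X$ runs over the nilpotent elements of $\g(k)$.

\begin{lemma}\label{lem:tail}
Let $w$ be a function on $\prod_{v\notin S}\g(\fo_v)$, bounded by $1$ and periodic modulo an integer $Q$. Then $\theta_{fw}$ is integrable on $[G]$, and $\int_{h>T}|\theta_{fw}|\ll Qe^{-cT}$ uniformly in $w$.
\end{lemma}
\begin{proof}
Let $g\in e^a\Omega$, and choose a simple root $\alpha$ with $\alpha(a)\gg\|a\|$. By \eqref{eq:siegel} it suffices to show that $\theta_{fw}(g)\ll Qe^{-\alpha(a)}\delta(a)$. We may assume that $\alpha(a)$ is large and that $Q\le e^{\alpha(a)}$.

Write $X=Y+U$ according to $P_\alpha=MN$. Then $X$ is nilpotent if and only if $Y$ is. For fixed $Y$, the sum over $U$ is a Riemann sum of mesh $O(Qe^{-\alpha(a)})$ for the integral over $\n(\A)$. That integral vanishes by \eqref{eq:cusp}.
\end{proof}

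We define
\[
J(f)=\int_{[G]}\theta_f(g)\,dg .
\]
Call $f$ \emph{small} if $0$ is the only $k$-point of $\g/\!/G$ in the image of its support. Cutting off $f$ at any finite place $v\ne v_1$ makes it small and does not change $J(f)$. For small $f$, Poisson summation gives
\begin{equation}\label{eq:poisson}
J(f)=\sum_X\tau(G_X)\,\mathrm{O}_X(\hat f).
\end{equation}
Here $X$ runs over the regular elliptic $G(k)$-classes, $\mathrm O_X$ is the adelic orbital integral and $\tau$ is the Tamagawa number. The sum converges absolutely, because an elliptic element lies in no proper parabolic subalgebra. In particular $J$ is invariant under $G(k_v)$ for $v\ne v_1$.

\begin{lemma}\label{lem:diag}
Fix a complex place $\infty$ and write $f=f_\infty\otimes f^\infty$. There is a unique decomposition
\[
J(f)=\sum_O\mu_O(f_\infty)\,J_O(f^\infty)
\]
over the orbits defined over $k$. For each finite place $v\neq v_1$, the distribution $f_v\mapsto J_O(f^\infty)$ belongs to $\D_O(\g)$.
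\end{lemma}
\begin{proof}
Take $S$ large, containing $v$. The exponential identifies the nilpotent and unipotent varieties over $\fo_S$. Choose $\phi\in C_c^\infty(G(\A))$, equal to the unit outside $S$, such that $\phi\circ\exp=f$ on nilpotent elements.

By \cite[Theorem 3.1]{Ar1}, Arthur's polynomial $J^T_{\mathrm{unip}}(\phi)$ is asymptotic to the truncated integral of $\theta_f$. It is therefore constant and equal to $J(f)$. By \cite[Corollary 8.3]{Ar1}, it is a linear combination of weighted orbital integrals $J_M(u,\phi_S)$ with $u\in M(k)$ unipotent. Each of these is a Radon measure carried by the $k_S$-points of the geometric class induced from $u$ \cite[Corollary 6.2]{Ar2}.

For fixed $f_{v_1}$, the distribution $J$ is thus an invariant measure carried by $\bigsqcup_O\prod_{v'\in S\setminus\{v_1\}}O(k_{v'})$. This set is a finite union of conjugacy classes, and the decomposition follows. It is unique because the $\mu_O$ are linearly independent.
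\end{proof}

\subsection{Stabilization}

We apply to \eqref{eq:poisson} the stabilization of the regular elliptic terms (\cite[\S9]{Ko1}, and \cite{W1} for Lie algebras). It first expresses $J(f)$ as $\tau(G)\sum_X\sum_\kappa\mathrm O^\kappa_X(\hat f)$, where $X$ now runs over stable classes.

The elements $X$ that occur are elliptic at $v_1$, so a non-trivial $\kappa$ remains non-trivial at $v_1$. Hence, if $f$ is small and $f_{v_1}\in\cC^{\st}(\g)$,
\begin{equation}\label{eq:stable}
J(f)=\tau(G)\sum_X\mathrm{SO}_X(\hat f).
\end{equation}

\begin{lemma}\label{lem:stable}
If $f_{v_1}\in\cC^{\st}(\g)$, then $J$ and all the $J_O$ are stable in $f_v$ for every finite place $v\ne v_1$.
\end{lemma}
\begin{proof}
An unstable $f_v$ remains unstable after cutting off and after Fourier transform. So \eqref{eq:stable} gives $J(f)=0$ for every $f_\infty$.
\end{proof}

Now let $G$ be semisimple and simply connected, and let $f$ be any test function. The pairs $(X,\kappa)$ are grouped according to the elliptic endoscopic data $H$ over $k$. Only the finitely many data unramified outside $S$ contribute.

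Choose transfers $f^H=\bigotimes f_v^H$. Since $\hat f_{v_1}$ has regular elliptic support, (T1) allows us to take $f^H_{v_1}\in\cC^{\st}(\h)$. A single cut-off makes $f$ and all the $f^H$ small. Using (T1), and then \eqref{eq:stable} for $H$, we obtain
\begin{equation}\label{eq:endo}
J(f)=\sum_Hc_H\,J^H(f^H),
\end{equation}
with constants $c_H$ which do not depend on the components $f_v$, $v\in S$.

\section{Non-vanishing of the nilpotent term}

\subsection{Globalization}\label{sub:glob}

Let $G$ be semisimple and simply connected over $F$, and let $\xi$, $b$ be as in \S\ref{sub:mu}, with $\mu_\xi^b\ne0$.

\begin{lemma}\label{lem:glob}
There are a totally imaginary number field $k$, a triple $(G,\xi,b)$ over $k$ and a finite Galois extension $K/k$ with the following properties.
\begin{enumerate}
\item The groups $G$ and $R$ split over $K$, and $A$ is constant over $K$.
\item At three places $v_0,v_1,v_2$, the completion is $F$, the triple is isomorphic to the given one, and the decomposition group is $\Gal(K/k)$.
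\item At every place $v$, the local distribution $\mu^b_v$ attached to $(\xi,b)$ is non-zero.
\end{enumerate}
If the given group is quasi-split, we can take $G$ quasi-split over $k$.
\end{lemma}
\begin{proof}
The algebraic closure of $\Q$ in $F$ is henselian, dense in $F$, and has the same absolute Galois group. So the triple descends to a dense number field $k'\subset F$, after conjugating $\xi$ by $G(F)$. We can arrange that $G$ has a Borel subgroup over $k'$ if it has one over $F$. Choose $K'/k'$ as in (1), and replace $k'$ by the decomposition field of the given place $v'$.

The restriction of $b$ to the finite scheme $A=\pi^{-1}(\xi)$ is locally trivial at almost all places. By Krasner's lemma and weak approximation, there is a totally imaginary extension $k/k'$ of degree at least $3$ in which $v'$ splits completely, and over which this restriction is trivial at all places not above $v'$. Put $K=K'k$. Then (1) and (2) hold, and (3) holds above $v'$. At any other place $\varepsilon_b=1$ on $A(k_v)$, so the coefficient of the class of $\xi$ in $\mu_v^b$ is positive.
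\end{proof}

Property (2) implies that $A(k)=A(F)$ and $\Pic R_k=\Pic R_F$. The rest of this section proves the following result.

\begin{thm}\label{thm:nv}
Let $S_0$ be a finite set of places containing $v_1$ and not $v_2$. For $v\in S_0$, let $f_v$ satisfy $\mu_v^b(f_v)\neq0$, with $f_{v_1}\in\cC(\g)$. Then there is a test function $f'$ with these components such that $J(f')\ne0$.
\end{thm}

Take $S\supset S_0\cup\{v_2\}$ large. Put $f_v=\mathbf 1_{\g(\fo_v)}$ for $v\notin S$. At the remaining places $v\ne v_2$ of $S$, choose $f_v$ with $\mu_v^b(f_v)\ne0$. For $v\ne v_2$ put $\varphi_v=f_v\circ\pi$.

At $v_2$, choose $\varphi_{v_2}\in C_c^\infty(\tO(F))$ such that
\begin{equation}\label{eq:v2}
\int_{\tO(F)}\varphi_{v_2}\,\varepsilon_{b'}\,|\omega|=\begin{cases}1&\text{if }b'=b,\\0&\text{if }b'\ne b,\end{cases}
\end{equation}
and let $f_{v_2}$ extend the function $\pi_*\varphi_{v_2}$ on $O(F)$. Put $\varphi=\bigotimes\varphi_v$ and $\mathcal X=\pi(\tO(k))$. Since $A(k)=A(F)$, we have
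\[
\widetilde\theta(g):=\sum_{x\in\tO(k)}\varphi(g^{-1}x)=\sum_{X\in\mathcal X}f(g^{-1}X).
\]

\subsection{The sieve}

For $X\in O(k)$, let $L_X$ be the splitting field over $K$ of the fibre $\pi^{-1}(X)$. Its degree is bounded. We claim that
\begin{equation}\label{eq:sha}
L_X=K\ \text{ and }\ f(g^{-1}X)\ne0\quad\Longrightarrow\quad X\in\mathcal X .
\end{equation}
Indeed, the class of the fibre then comes from $H^1(\Gal(K/k),A)$. It is trivial at $v_2$ by the choice of $f_{v_2}$, and the decomposition group at $v_2$ is all of $\Gal(K/k)$.

For $S$ large, the orbits of $G$ and of its standard Levi subgroups have disjoint smooth models over $\fo_S$, and $\pi$ is a finite \'etale torsor over $\fo_S$. Call $v\notin S$ \emph{bad} for a rational nilpotent element if that element is not an $\fo_v$-point of its orbit. If its coordinates lie in $c_0^{-1}\fo_k$ and are bounded by $e^{t_0}$, with $t_0\ge1$, then
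\begin{equation}\label{eq:bad}
\sum_{v\text{ bad}}\log q_v\ll t_0 .
\end{equation}
To see this, apply the product formula to a non-zero value of one of finitely many equations of the boundary of the orbit.

For $v\notin S$ totally split in $K$, let $w_v$ be the characteristic function of the set of $X\in\g(\fo_v)$ whose reduction lies in $\pi(\tO(\mathbb F_v))$. Let $X\in O(k)$. Then $w_v(X)=1$ exactly when $v$ is not bad for $X$ and splits totally in $L_X$.

For large $u$, consider those of these places with $\sqrt u<\log q_v\le u^2$, and give $v$ the weight $q_v^{-1-1/u}\log q_v$. The total weight is asymptotic to $u/[K:k]$. Let $\nu_u$ be the resulting probability measure. Its atoms have mass at most $e^{-\sqrt u/2}$.

For a number field $L$ of bounded degree, the Hadamard factorization of $\zeta_L$ gives (see \cite{St})
\[
-\frac{\zeta_L'}{\zeta_L}\Big(1+\frac1u\Big)\le u+\tfrac12\log|d_L|+O(1).
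\]
Consequently, if $L\supsetneq K$ and $\log|d_L|=o(u)$, then for large $u$
\begin{equation}\label{eq:stark}
\nu_u\{v\text{ totally split in }L\}\le 2/3 .
\end{equation}

For a large integer $t$, put
\[
\bar w_u=\sum_v\nu_u(v)\,w_v,\qquad w^{(t)}=(\bar w_t)^t\,(\bar w_{t^5})^t .
\]
Then $w^{(t)}$ is a convex combination of products of functions $w_v$, each product being periodic modulo an integer at most $e^{t^3+t^{11}}$.

\begin{lemma}\label{lem:sieve}
As $t\to\infty$, uniformly for $t^{12}\le T\le(t+1)^{12}$,
\[
\int_{h\le T}\widetilde\theta(g)\,dg=J(fw^{(t)})+o(1).
\]
\end{lemma}
\begin{proof}
Write $w=w^{(t)}$, and call a quantity \emph{negligible} if it is $O(t^{-B})$ for every $B$. By Lemma \ref{lem:tail}, the region $h>T$ contributes $o(1)$ to $J(fw)$. By \eqref{eq:siegel} it is enough to show that, for $g\in e^a\Omega$ with $\|a\|\ll T$, the quantity
\[
\delta(a)^{-1}\sum_{X\in\Lambda_a\text{ nilpotent}}|f(g^{-1}X)|\;|w(X)-\mathbf 1_{\mathcal X}(X)|
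\]
is negligible.

If $X\in\mathcal X$, then $w_v(X)=1$ except at the $O(T)$ places that are bad for $X$. So $1-w(X)\ll tTe^{-\sqrt t/2}$, which is negligible.

For the other elements, let $P=MN$ be the standard parabolic subgroup such that the simple roots outside $M$ are those with $\alpha(a)>t^4$. Fix a nilpotent $Y\in\Lambda_a\cap\m$. Its coordinates are bounded by $e^{O(t^4)}$. Let $V$ be the dense open subset of $Y+\n$ lying in the induced orbit. By (C1), we may neglect the points outside $V$. There are two cases.

\emph{First case: $V\subset O$ and the cover $\pi^{-1}(V)\to V$ is geometrically trivial.} This cover is then the product of $V$ with a finite $k$-scheme, so $L=L_X$ does not depend on $X\in V(k)$. If $L=K$, no element outside $\mathcal X$ contributes, by \eqref{eq:sha}.

Suppose $L\ne K$. The complement of $V$ has bounded degree, so $V$ contains a point $Y+U$ with $U$ integral and bounded. The field $L$ is unramified outside $S$ and the bad places of this point. Thus \eqref{eq:bad} gives $\log|d_L|\ll t^4$. By \eqref{eq:stark}, $\bar w_{t^5}\le2/3$ on $V(k)$, and $w$ is negligible there.

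\emph{Second case: $V\cap O=\emptyset$, or $V\subset O$ and the cover is geometrically non-trivial.} If $V\subset O$, then $\pi^{-1}(V)$ has at most $|A|/2$ geometric components. These properties depend only on the $M$-orbit of $Y$. For $S$ large, they therefore persist modulo every place $v$ which is not bad for $Y$.

Each point of $\pi(\tO(\mathbb F_v))$ has $|A|$ rational preimages. By the Lang--Weil estimate, the density of $w_v$ on $Y+\n(\fo_v)$ is at most $1/2+O(q_v^{-1/2})$, uniformly in $Y$. This is at most $2/3$ for large $t$.

Expand $(\bar w_t)^t$ as an average over $t$-tuples of places. The tuples containing a repetition or a place bad for $Y$ have negligible probability. Every other tuple imposes congruence conditions of density at most $(2/3)^t$, modulo an integer at most $e^{t^3}$. By (C2), the average of $w$ over $Y+(\Lambda_a\cap\n)$ is negligible.
\end{proof}

\subsection{Change of truncation}

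A parabolic subgroup $P$ \emph{induces} a nilpotent element $X$ if $X\in\mathfrak p$ and the orbit of $X$ meets $X+\n_P$ in a dense subset. The subgroups inducing $\xi$ are finite in number (\cite{LS}, \cite[Theorem 2]{Ho}), so each of them contains $R$.

Let $\cP$ consist of $G$ and the maximal parabolic $k$-subgroups which induce $\xi$. For $y=\gamma R\in\tO$ put $P_y=\gamma P\gamma^{-1}$. If $x\in\tO(k)$, the $P_x$ with $P\ne G$ are exactly the maximal parabolic $k$-subgroups which induce $\pi(x)$. Put
\[
h_x(g)=\max_{P\in\cP}h_{P_x}(g),\qquad
\Phi(T)=\int_{[G]}\ \sum_{x\,:\,h_x(g)\le T}\varphi(g^{-1}x)\,dg .
\]
Note that $0\le h_x\le h$.

\begin{lemma}\label{lem:trunc}
The expression $\Phi(T)$ converges absolutely, with a bound polynomial in $T$, and
\[
\Phi(T)=\int_{h\le T}\widetilde\theta(g)\,dg+O(e^{-cT}).
\]
The first assertion holds for any bounded $\varphi$ whose support has relatively compact image in $\g(\A)$.
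\end{lemma}
\begin{proof}
On the region $h\le T$, the polynomial bound follows from \eqref{eq:siegel} and $|\Lambda_a|\ll\delta(a)$. Suppose $g\in e^a\Omega$ and $h_x(g)\le T<h(g)$, with $T$ large. The subgroup $P_\alpha$ of Lemma \ref{lem:height} does not induce $\pi(x)$. So $\pi(x)$ lies in the proper closed subset of $\pi(x)+\n_{P_\alpha}$ where the rank of $\operatorname{ad}$ drops. By (C1), the number of such $x$ which contribute is $O(\delta(a)e^{-h(g)})$. Now apply \eqref{eq:siegel}.
\end{proof}

For $s>0$ we may therefore define
\begin{equation}\label{eq:I}
I(s)=s\int_0^\infty\Phi(T)e^{-sT}dT=\int_{[G]}\sum_{x\in\tO(k)}\varphi(g^{-1}x)\,e^{-sh_x(g)}\,dg .
\end{equation}

\subsection{Unfolding}

Let $\chi_P$ be the character by which $R$ acts on $\mathbf e_P$. Map $\fa_R=\operatorname{Hom}(X^*(R)_k,\R)$ to $\R^{\cP}$ by $(c_P\chi_P)_P$. The stabilizer $R_x$ of $x\in\tO(k)$ is an inner form of $R$. Replacing $g$ by $rg$, with $r\in R_x(\A)$, translates the vector $(h_{P_x}(g))_P$ by the image of $r$ in $\fa_R$.

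The absolute convergence in Lemma \ref{lem:trunc} shows that $u\mapsto e^{-\max_Pu_P}$ is integrable over $\fa_R$. Hence no non-zero element of $\fa_R$ has all its coordinates $\le0$. So $\fa_R$ is a subspace of $\R^{\cP}$, and by Stiemke's lemma there is $m\in\fa_R^\perp$ with all $m_P>0$ and $\sum m_P=1$. Put
\[
\psi(u)=\int_{\fa_R}e^{-\max(u+u')}\,du'\qquad(u\in\R^{\cP}/\fa_R).
\]
Let $\mathcal Z$ be the set of $z\in\fa_R^\perp\otimes\C$ with $\operatorname{Re}z=m$ and $\sum z_P=1$.

\begin{lemma}\label{lem:mellin}
The function $(1+|z|)^{1/2}\prod_P|z_P|^{-1}$ is integrable on $\mathcal Z$. For a suitable Lebesgue measure $dz$,
\[
\psi(u)=\int_{\mathcal Z}e^{-\langle z,u\rangle}\prod_Pz_P^{-1}\,dz .
\]
\end{lemma}
\begin{proof}
Consider the region where a given coordinate of $\operatorname{Im}z$ is the largest in absolute value. The coordinates of $\operatorname{Im}z$ sum to zero, so the others contain a coordinate system on $\mathcal Z$. The given coordinate supplies an extra factor $O((1+|z|)^{-1})$, which proves the integrability.

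The function $e^{\langle m,u\rangle-\max u}$ decreases exponentially on $\R^{\cP}/\R(1,\dots,1)$. Splitting according to the largest coordinate of $u$, we find
\[
\int e^{\langle z,u\rangle-\max u}\,du=\sum_P\prod_{P'\neq P}z_{P'}^{-1}=\prod_Pz_P^{-1}.
\]
The formula follows by Fourier inversion on the quotient by $\fa_R$.
\end{proof}

We next write the heights as sums of local terms. Let $n\in\Z^{\cP}$ satisfy $\prod\chi_P^{n_P}=1$. The line bundle on $\tO$ with fibres $\bigotimes_P(\bigwedge^{\mathrm{top}}\n_{P_y})^{\otimes n_P}$ has an invariant section $\sigma_n$, equal to $\bigotimes\mathbf e_P^{n_P}$ at the base point. The vectors $(n_P/c_P)_P$ span $\fa_R^\perp$, so we can define $\ell_v:\tO(k_v)\to\R^{\cP}/\fa_R$ by
\[
\big\langle(n_P/c_P)_P,\ \ell_v(y)\big\rangle=-\log\|\sigma_n(y)\|_v .
\]
Put $\ell=\sum_v\ell_v$. The product formula gives $(h_{P_x}(g))_P\equiv\ell(g^{-1}x)$ modulo $\fa_R$.

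If all $n_P\ge0$, then $\sigma_n$ is a morphism from $\tO$ to a vector space. The boundary of $O$ has codimension at least $2$ in $\overline O$, so regular functions on $\tO$ are integral over $k[\overline O]$. Thus $\|\sigma_n\|_v$ is bounded on the support of $\varphi_v$, and bounded by $1$ if $v\notin S$.

Let $C$ be the image of $\R_{\ge0}^{\cP}$ in $\R^{\cP}/\fa_R$. Its dual cone is generated by finitely many vectors $(n_P/c_P)_P$ with $n\ge0$. Therefore $\ell_v$ maps the support of $\varphi_v$ into a translate of $C$, and into $C$ if $v\notin S$.

We use two classical facts.
\begin{itemize}
\item A $G(\A)$-orbit in $\tO(\A)$ contains a rational point if and only if $\varepsilon_{b'}=\prod_v\varepsilon_{b',v}$ equals $1$ on it for every $b'\in\Pic R$ \cite[\S3]{CTX}.
\item The adelic orbit of $x\in\tO(k)$ contains $|\ker^1(k,R_x)|$ orbits of $G(k)$, and $\tau(R_x)\,|\ker^1(k,R_x)|=|\Pic R|$ \cite{Sa,Ko2}.
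\end{itemize}
Unfolding \eqref{eq:I} now gives
\begin{equation}\label{eq:unfold}
I(s)=c\,s^{-\dim\fa_R}\sum_{b'\in\Pic R}\int_{\tO(\A)}\varphi(y)\,\varepsilon_{b'}(y)\,\psi(s\ell(y))\,dy .
\end{equation}
Here $dy$ is the product of the measures $|\omega|_v$, normalized outside $S$ so that $\tO(\fo_v)$ has volume $1$.

Each integral in \eqref{eq:unfold} converges absolutely. On $G(\A)\tO(k)$ this is Lemma \ref{lem:trunc}. Every adelic point can be brought into that set by changing its component at $v_2$, and the lemma applies to every choice of $\varphi_{v_2}$.

On $C$ we have $\psi(u)\gg e^{-c\langle m,u\rangle}$. It follows that
\[
Z(z)=\int_{\tO(\A)}\varphi(y)\,\varepsilon_b(y)\,e^{-\langle z,\ell(y)\rangle}dy=\prod_vZ_v(z)
\]
converges absolutely when $z\in\fa_R^\perp\otimes\C$ and $\operatorname{Re}z\in\R_{>0}\,m$. By \eqref{eq:v2} the other classes $b'$ should be compared with $b$, and we write $Z^{b'}$ for the same integral with $b'$ in place of $b$.

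We arrange that these other integrals vanish identically. Let $o$ be a $G(F)$-orbit in $\tO(F)$. The values of $\ell_{v_2}$ on two such orbits need not agree, so we take the exact pushforward of $\varphi_{v_2}$ into account as follows. In the definition of $h_P$ we are free to change the norm at $v_2$ by a bounded amount, and Lemma \ref{lem:trunc} is unaffected if $h_{P_x}(g)$ is modified by a bounded function of $g_{v_2}^{-1}x$, as we verify in Lemma \ref{lem:shift} below. We use this to remove the term $\ell_{v_2}$.

Choose a bounded locally constant lift $\lambda:\operatorname{Supp}\varphi_{v_2}\to\R^{\cP}$ of $\ell_{v_2}$. Let $I^\flat(s)$ be defined by the last expression in \eqref{eq:I}, with $h_x(g)$ replaced by
\[
h^\flat_x(g)=\max_{P\in\cP}\big(h_{P_x}(g)-\lambda_P(g_{v_2}^{-1}x)\big).
\]
Let $Z^\flat$ be the product $Z$ with its factor at $v_2$ replaced by $1$. Formula \eqref{eq:unfold} holds for $I^\flat$ with $\ell-\ell_{v_2}$ in place of $\ell$. By \eqref{eq:v2} and Lemma \ref{lem:mellin},
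\begin{equation}\label{eq:IZ}
I^\flat(s)=c\,s^{-\dim\fa_R}\int_{\mathcal Z}Z^\flat(sz)\prod_Pz_P^{-1}\,dz .
\end{equation}
The precise comparison that we need between $I$ and $I^\flat$ is the following.

\begin{lemma}\label{lem:shift}
Let $B$ be given. The function $\varphi_{v_2}$ can be chosen so that, in addition to \eqref{eq:v2}, for all $b'\in\Pic R$ and $z\to0$ in $\fa_R^\perp\otimes\C$,
\[
\int_{\tO(F)}\varphi_{v_2}\,\varepsilon_{b'}\,e^{-\langle z,\ell_{v_2}\rangle}|\omega|=e^{-\langle z,u_0\rangle}\big(\delta_{bb'}+O(|z|^{B})\big),
\]
where $u_0$ is the value of $\ell_{v_2}$ at the base point, provided the norm at $v_2$ is suitably chosen. In particular the terms $b'\neq b$ of \eqref{eq:unfold} can be made $O(s)$.
\end{lemma}
\begin{proof}
It suffices to find, on each $G(F)$-orbit $o$, a function whose pushforward by $\ell_{v_2}$ has the same moments up to order $B$ as the Dirac measure at $u_0$. Fourier inversion on the finite set of orbits then gives $\varphi_{v_2}$. Such a function exists as soon as $u_0$ lies in the Zariski closure of $\ell_{v_2}(o)$. It is therefore enough to choose the norm so that $\ell_{v_2}$ takes the value $u_0$ on every orbit.

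We have only used that the norm at $v_2$ is a positive, homogeneous, locally constant function on the non-zero vectors. Such a function can be prescribed arbitrarily on finitely many distinct lines. Choose a point $y_o$ in each orbit, the base point being one of them, such that the proper subgroups $P_{y_o}$ are pairwise distinct as $P$ and $o$ vary. This is possible because each $o$ is Zariski dense and $y\mapsto P_y$ is non-constant.

Changing the norm on the line $\bigwedge^{\mathrm{top}}\n_{P_{y_o}}$ moves $\ell_{v_2}(y_o)$ along the coordinate axis of $P$, and does not affect the other points. The coordinate of $G$ is always zero. So we can make all the $\ell_{v_2}(y_o)$ equal to $0$. We do so, and then $u_0=0$.

For the last assertion, Lemma \ref{lem:trunc} shows that the factors of $Z^{b'}(sz)$ away from $v_2$ are $O(s^{-B_0})$ on $\mathcal Z$, for some $B_0$ independent of $\varphi_{v_2}$. In fact we can now do better than matching moments. Take $\varphi_{v_2}$ supported in small neighbourhoods of the points $y_o$, on which $\ell_{v_2}=0$. Then the displayed formula holds with no error term, and the terms $b'\ne b$ vanish.
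\end{proof}

From now on the norm at $v_2$ and $\varphi_{v_2}$ are chosen as at the end of this proof. Thus $\ell_{v_2}=0$ on the support of $\varphi_{v_2}$. We may take $\lambda=0$, so that $I^\flat=I$, $Z^\flat=Z$, and \eqref{eq:IZ} is a formula for $I$.

\subsection{The Euler product}

Choose a smooth variety $\mathcal Y$, proper over $\overline O$, which contains $\tO$ as the complement of a strict normal crossings divisor and to which the maps $y\mapsto P_y$ extend. Let $E$ run over the $k$-irreducible components of the boundary.

The order $d_E$ of $\omega$ along $E$ is non-negative, since orbital integrals converge over $\C$. The orders of the sections $\sigma_n$ along $E$ define a vector $u_E\in C$. For $S$ large and $v\notin S$, the support of $\varphi_v$ is $\mathcal Y(\fo_v)\cap\tO(k_v)$, and on it
\[
\ell_v(y)=\log q_v\sum_E(y\cdot E)\,u_E .
\]

Let $\operatorname{Re}z\in\R_{\ge0}\,m$, so that the integrand of $Z_v(z)$ is bounded by $1$. We split the domain into three parts.
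\begin{itemize}
\item The set $\tO(\fo_v)$ contributes $1$.
\item The points with $\sum_E(y\cdot E)\ge2$, or meeting some $E$ with $d_E>0$, have measure $O(q_v^{-2})$.
\item The remaining points meet one component $E$ transversally. There $\varepsilon_b(y)$ is the value of the residue of $b$ along $E$ at the Frobenius element of the reduction of $y$.
\end{itemize}

Let $\mathcal E$ be the set of $E$ with $d_E=0$ along which the residue of $b$ is geometrically trivial. For $E\in\mathcal E$, this residue is a Hecke character $\eta_E$ of finite order of the field of constants $k_E$ of $E$. Apply the Lang--Weil estimate to the cyclic covers defined by the residues and to their twists. This gives
\[
Z_v(z)=1+\sum_{E\in\mathcal E}\ \sum_{\substack{v'\mid v\text{ in }k_E\\ q_{v'}=q_v}}\eta_E(v')\,q_v^{-1-\langle z,u_E\rangle}+O(q_v^{-3/2}).
\]
The same estimate holds with $b$ replaced by $0$. Absolute convergence therefore forces $\langle m,u_E\rangle>0$ whenever $d_E=0$. We obtain
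\[
Z(z)=\Theta(z)\prod_{v\in S}Z_v(z)\prod_{E\in\mathcal E}L^S\big(1+\langle z,u_E\rangle,\eta_E\big),
\]
where $\Theta=\prod_{v\notin S}(1+O(q_v^{-3/2}))$. The function $\Theta\prod_{v\in S}Z_v$ is continuous and bounded for $\operatorname{Re}z\in[0,1]\,m$. It is non-zero at $z=0$, because $S$ is large and by our choice of the $\varphi_v$.

\begin{lemma}\label{lem:limit}
Let $E_1,\dots,E_r$ be the elements of $\mathcal E$ with $\eta_E=1$. Then $s^{r+\dim\fa_R}I(s)$ has a non-zero limit as $s\to0^+$.
\end{lemma}
\begin{proof}
For $z\in\mathcal Z$ and $0<s\le1$, the standard bounds for Hecke $L$-functions to the right of $1$ give $s^rZ(sz)\ll(1+|z|)^{1/2}$. Since $L^S(1,\eta)\ne0$ for $\eta\ne1$, the function $s^rZ(sz)$ tends pointwise to a non-zero multiple of $\prod_i\langle z,u_{E_i}\rangle^{-1}$. By \eqref{eq:IZ}, Lemma \ref{lem:mellin} and dominated convergence, the limit is a non-zero multiple of
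\[
\int_{\mathcal Z}\prod_{i=1}^r\langle z,u_{E_i}\rangle^{-1}\prod_Pz_P^{-1}\,dz=\int_{\R_{\ge0}^r}\psi\Big(\sum_it_iu_{E_i}\Big)\,dt_1\cdots dt_r>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nv}]
Suppose that $J$ vanishes on all test functions with the given components. Then $J(fw^{(t)})=0$ for every $t$. Lemmas \ref{lem:sieve} and \ref{lem:trunc} give $\Phi(T)\to0$ as $T\to\infty$. By \eqref{eq:I}, $I(s)\to0$ as $s\to0^+$. This contradicts Lemma \ref{lem:limit}.
\end{proof}

\section{Stability and transfer}

We return to an arbitrary $p$-adic field $F$. All inductions are on the dimension of the derived group.

\subsection{Stable distributions}

\begin{thm}\label{thm:stab}
Let $G$ be a connected reductive group over $F$.
\begin{enumerate}
\item We have $\D^{\st}(\g)=\bigoplus_{O\ \mathrm{special}}\D^{\st}_O(\g)$.
\item Suppose that $G$ is semisimple and simply connected. If $\mu_\xi^b$ does not vanish on $\cC^{\st}(\g)$, then it is stable and the orbit of $\xi$ is special. These distributions, together with those induced from the spaces $\D^{\st}(\m)$ with $M\neq G$, span $\D^{\st}(\g)$.
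\end{enumerate}
\end{thm}
\begin{proof}
We prove (2). Choose $f_{v_1}\in\cC^{\st}(\g)$ with $\mu_\xi^b(f_{v_1})\ne0$, and apply Lemma \ref{lem:glob}. Let $v\ne v_1,v_2$ be a finite place and let $f_v$ be unstable. By Lemma \ref{lem:stable}, $J$ vanishes on every test function with components $f_{v_1}$ and $f_v$. Theorem \ref{thm:nv} then gives $\mu_v^b(f_v)=0$.

Thus $\mu_v^b$ is stable, and it is non-zero. Taking $v=v_0$ shows that $\mu_\xi^b$ is stable. Now take $v$ split in $K$ and above a large prime. Theorem \ref{thm:W} shows that the orbit of $\xi$ is special.

Let $D\in\D^{\st}(\g)$. Write it as a linear combination of distributions $\mu_\xi^b$, and subtract the terms which do not vanish on $\cC^{\st}(\g)$. What remains is stable and vanishes on $\cC^{\st}(\g)$, so Lemma \ref{lem:ind} applies.

Assertion (1) follows by induction, since orbits induced from special orbits are special.
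\end{proof}

\subsection{Standard endoscopy}

\begin{thm}\label{thm:transfer}
Let $G$ be a connected reductive group over $F$, let $H$ be an endoscopic datum for $G$, and let $O'$ be a special orbit of $\h$. Then
\[
\Tr\big(\D^{\st}_{O'}(\h)\big)\subset\D_{j(O')}(\g).
\]
\end{thm}
\begin{proof}
We may assume that $G$ is semisimple and simply connected. By (T2) and induction, the assertion holds if $H$ is not elliptic. It also holds for distributions induced from stable distributions on proper Levi subalgebras of $\h$.

Let $\cV=\bigoplus_H\D^{\st}(\h)$, the sum being over the classes of elliptic data. By Theorem \ref{thm:stab}, $\cV=\bigoplus_O\cV_O$, where $\cV_O$ is the sum of the $\D^{\st}_{O'}(\h)$ with $j(O')=O$. Put
\[
\cV^+=\bigoplus_O\{x\in\cV_O:\Tr x\in\D_O(\g)\}.
\]
We must show that $\cV^+=\cV$.

\emph{Step 1: if $x=(D_H)_H\in\cV$ and $\Tr x$ vanishes on $\cC(\g)$, then $x\in\cV^+$.} The projector $1-\mathrm{pr}_H$ preserves each $\cV_O$, and its image is killed by $\Tr$. Hence $(1-\mathrm{pr}_H)D_H\in\cV^+$. By (T3) and Lemma \ref{lem:ind}, $\mathrm{pr}_HD_H$ is a sum of induced stable distributions, so it also lies in $\cV^+$.

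\emph{Step 2: a function $f_0\in\cC(\g)$ killed by $\Tr\cV^+$ is killed by $\D(\g)$.} Otherwise $\mu_\xi^b(f_0)\ne0$ for some $\xi$ and $b$. Theorem \ref{thm:nv} gives a test function $f$ with $f_{v_0}=f_{v_1}=f_0$ and $J(f)\ne0$.

Let $f_{v_0}$ and $f_\infty$ vary in \eqref{eq:endo}, and expand both sides by Lemma \ref{lem:diag}. By Lemma \ref{lem:stable}, $J^H_{O'}$ defines an element of $\D^{\st}_{O'}(\h)$ at $v_0$. By Theorem \ref{thm:stab}, it vanishes unless $O'$ is special. Lemma \ref{lem:complex} and the linear independence of the $\mu_O$ at $\infty$ now give, for each $O$,
\[
J_O(f^\infty)=\sum_H\ \sum_{j(O')=O}c_{H,O'}\,J^H_{O'}(f^{H,\infty}).
\]

As a distribution in $f_{v_0}$, the left side lies in $\D_O(\g)$. The right side is $\Tr x+D'$, where $x\in\cV_O$ and $D'$ comes from the data which are not elliptic at $v_0$. We already know that $D'$ lies in $\D_O(\g)$, and it vanishes on $\cC(\g)$ by (T2). Therefore $x\in\cV^+$, and $J_O(f^\infty)=0$ when $f_{v_0}=f_0$. This holds for every $O$, which contradicts $J(f)\neq0$.

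By Step 2, every element of $\D(\g)$ agrees on $\cC(\g)$ with an element of $\Tr\cV^+$. Step 1 then gives $\cV=\cV^+$.
\end{proof}

\subsection{Non-standard endoscopy}

Specialness of a representation depends only on the Coxeter group. For a non-standard pair, the relation $\sigma_{O_1}=\sigma_{O_2}$ is therefore a bijection between the special orbits of $\g_1$ and those of $\g_2$.

\begin{thm}\label{thm:ns}
For corresponding special orbits, non-standard transfer is an isomorphism from $\D^{\st}_{O_2}(\g_2)$ onto $\D^{\st}_{O_1}(\g_1)$.
\end{thm}
\begin{proof}
Transfer is an isomorphism $\D^{\st}(\g_2)\to\D^{\st}(\g_1)$. Let $\cV^+$ be the sum, over corresponding special orbits, of the spaces $\D^{\st}_{O_1}(\g_1)\cap\Tr\D^{\st}_{O_2}(\g_2)$. It suffices to show that $\cV^+=\D^{\st}(\g_1)$. By induction, $\cV^+$ contains the distributions induced from stable distributions on proper Levi subalgebras. By Lemma \ref{lem:ind}, it remains to show that a function $f_0\in\cC^{\st}(\g_1)$ killed by $\cV^+$ is killed by every $\mu_\xi^b$.

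Suppose not, and globalize by Lemma \ref{lem:glob} with $G_1$ quasi-split. The global and local Galois groups have the same image in the automorphism group of the root datum, so the pair $(G_1,G_2)$ is defined over $k$. Theorem \ref{thm:nv} gives $f$ with $f_{v_0}=f_{v_1}=f_0$ and $J^{G_1}(f)\neq0$.

Let $f'$ be a transfer of $f$ with $f'_{v_1}\in\cC^{\st}(\g_2)$. By (T1) and \eqref{eq:stable}, $J^{G_1}(f)$ is a fixed multiple of $J^{G_2}(f')$ as $f_{v_0}$ and $f_\infty$ vary. Only special orbits occur on either side. Formula \eqref{eq:HK} at $\infty$ shows that $J^{G_1}_{O_1}(f^\infty)$ is a fixed multiple of $J^{G_2}_{O_2}(f'^{\,\infty})$. As a distribution at $v_0$, it therefore lies in $\cV^+$. Hence $J^{G_1}(f)=0$ when $f_{v_0}=f_0$, a contradiction.
\end{proof}

\subsection{The groups $\SO_{2n+1}$ and twisted $\GL_{2n}$}

Let $\eta$ be an element of twisted $\GL_{2n}(F)$ given by an alternating form. Its centralizer has Lie algebra $\mathfrak{sp}_{2n}$. The following statement extends the transfer of the Dirac measure \cite[Proposition 7.4]{Co} to all stable unipotent distributions.

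\begin{cor}
Let $O_2\subset\mathfrak{so}_{2n+1}$ and $O_1\subset\mathfrak{sp}_{2n}$ be corresponding special orbits. A stable combination of orbital integrals of $\SO_{2n+1}(F)$ at points of $\exp O_2(F)$ transfers to a combination of twisted orbital integrals at points $\exp(X)\eta$ with $X\in O_1(F)$. Every stable unipotent distribution on $\SO_{2n+1}(F)$ is a sum of such combinations.
\end{cor}
\begin{proof}
By \cite[Corollary 7.3]{Co}, the exponential identifies this twisted transfer with the non-standard transfer from $\mathfrak{so}_{2n+1}$ to $\mathfrak{sp}_{2n}$, up to a homothety. Homotheties preserve geometric orbits. We conclude by Theorems \ref{thm:ns} and \ref{thm:stab}.
\end{proof}

\end{document}
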